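\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title[Desmic tetrahedra and the Prym map]{Desmic tetrahedra and the Prym map, \\ with some rational moduli of abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli spaces of complex abelian fourfolds with a polarization of type $(1,2,2,2)$ or $(1,1,1,2)$ are rational. The same holds for principally polarized abelian fourfolds with a point of order two. To our knowledge these are the first Siegel modular varieties of degree at least four shown to be rational. We start from the Prym map $\mathfrak p:\mathcal R_{3,4}\to\mathcal A_4^{(1,2,2,2)}$, which has degree three. We construct its source from the quintic Del Pezzo surface and the Lagrangian Grassmannian $\mathbb L=LG(4,8)$, and we relate its fibres to a linear action of the Weyl group $W(F_4)$. It follows that $\mathfrak p$ is birationally equivalent to $\mathbb L/W(B_4)\to\mathbb L/W(F_4)$. As a consequence $\mathcal A_4$ has a unirational parametrization of odd degree.
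\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Three tetrahedra of $\mathbb P^3$ are called \emph{desmic} if, as quartic surfaces, they are members of one pencil. The configuration goes back to Stephanos, and Hudson's book on the Kummer surface opens with it, \cite{Hu}. In an orthonormal basis $e_0,\dots,e_3$ of $\mathbb C^4$, the vertices of the standard desmic tetrahedra are spanned by three sets of eight vectors:
\begin{equation}
\Phi_1=\{\pm e_j\},\qquad \Phi_2\cup\Phi_3=\{\tfrac12(\pm1,\pm1,\pm1,\pm1)\}.
\end{equation}
The number of minus signs is even in $\Phi_2$ and odd in $\Phi_3$. These $24$ vectors are the short roots of $F_4$, and triality permutes the three sets. In this paper we use them to solve a rationality problem for abelian fourfolds.

The moduli space $\mathcal A_g$ of principally polarized abelian varieties is rational for $g\le3$, the last case being due to Katsylo, \cite{Kat}. It is unirational for $g=4,5$, \cite{Cl, Do1}, and has nonnegative Kodaira dimension for $g\ge6$, \cite{HS, DSS, Wa}. For other polarizations and for level structures there are many rationality results on abelian surfaces, and some unirationality results in dimensions three and four; see \cite{HS, Kan, LS}. We know of no published proof of rationality for a Siegel modular variety of degree at least four.

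The usual access to these spaces is the Prym map. In \cite{V} Verra studies the map $\mathcal R_6\to\mathcal A_5$, whose monodromy group is $W(E_6)$. Using conic bundles over the quintic Del Pezzo surface, as in \cite{FV}, he proves that several finite covers of $\mathcal A_5$ are rational. To descend from such covers to the base one has to control the monodromy action on a rational model. We do this for the ramified analogue of that map.

Let $\mathcal R=\mathcal R_{3,4}$ be the moduli space of triples $(C,\eta,B)$, where $C$ is a smooth curve of genus $3$, $\eta\in\Pic^2C$ and $B\in|\eta^{\otimes2}|$ is reduced. It is irreducible of dimension $10$. A triple defines a double cover $\pi:\tilde C\to C$ branched on $B$, with involution $\iota$. Its Prym variety $P=(1-\iota)J\tilde C$ is a fourfold, on which the theta divisor of $J\tilde C$ induces a polarization of type $(1,2,2,2)$. So we have the Prym map
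\begin{equation}
\mathfrak p:\mathcal R\to\mathcal A:=\mathcal A_4^{(1,2,2,2)}.
\end{equation}
Among the Prym maps for ramified double covers of curves of positive genus, it is the only generically finite one of degree greater than one, \cite{NO}. We rely on two known results.

\begin{theorem}[\cite{BCV, NR}]\label{DEGREE}
The map $\mathfrak p$ is dominant of degree three.
\end{theorem}

\begin{theorem}[\cite{BL}]\label{DUAL}
Passing to the dual polarized abelian variety gives an isomorphism $\mathcal A_4^{(1,2,2,2)}\cong\mathcal A_4^{(1,1,1,2)}$.
\end{theorem}

Since $\mathcal R$ is unirational, see for instance \cite{KLV}, both spaces were known to be unirational. Our results are Theorems {\sf A, B, C} below.

\medskip
{\sf Theorem A} \emph{The moduli spaces $\mathcal A_4^{(1,2,2,2)}$ and $\mathcal A_4^{(1,1,1,2)}$ are rational.}
\medskip

The proof comes from a description of $\mathfrak p$. Let $U$ be the irreducible two dimensional representation of $\mathfrak S_3$. The scalar product of $\mathbb C^4$ and the determinant of $U$ give a symplectic form on
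\begin{equation}
V:=\mathbb C^4\otimes U.
\end{equation}
Let $\mathbb L$ be the Grassmannian of Lagrangian subspaces of $V$; it has dimension $10$. The group $W(F_4)$ acts on $\mathbb C^4$ by reflections and on $U$ through a homomorphism $\rho:W(F_4)\to\mathfrak S_3$, defined in section 2. Hence it acts on $\mathbb L$. The stabilizer of $\Phi_1$ is the subgroup $W(B_4)$, of index three.

\medskip
{\sf Theorem B} \emph{There is a commutative diagram of rational maps, with birational horizontal arrows,}
\begin{equation}\label{MAIN}
\begin{CD}
\mathcal R @>>> \mathbb L/W(B_4)\\
@V{\mathfrak p}VV @VVV\\
\mathcal A @>>> \mathbb L/W(F_4).
\end{CD}
\end{equation}
\emph{The monodromy group of $\mathfrak p$ is $\mathfrak S_3$. Both $\mathcal R$ and the Galois closure of $\mathfrak p$ are rational.}
\medskip

The same model reaches principal polarizations. Let $\mathcal{RA}_4$ be the moduli space of pairs $(A,\mu)$, where $A$ is a principally polarized abelian fourfold and $\mu\in A$ has order two. It contains as a divisor the Prym moduli space $\mathcal R_4$, whose rationality is due to Catanese, \cite{Ca}.

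\medskip
{\sf Theorem C} \emph{The moduli space $\mathcal{RA}_4$ is rational. In particular there is a dominant rational map $\mathbb P^{10}\dashrightarrow\mathcal A_4$ of odd degree $255$.}
\medskip

We do not decide whether $\mathcal A_4$ or $\mathcal A_5$ is rational, and we prove nothing about the type $(1,1,2,2)$.

Sections 2 and 3 recall what we need on $W(F_4)$ and on the tetragonal construction of Donagi and Nagaraj--Ramanan, \cite{Do2, NR}. In section 4 we attach to $L\in\mathbb L$ a plane quartic with a line bundle of degree two. This combines the Lagrangian degeneracy loci of \cite{EPW} with symmetric resolutions as in \cite{Be, FV, V}. Section 5 is the main step: it shows that triality on $\mathbb L$ induces the tetragonal construction. Section 6 proves the rationality of the quotients of $\mathbb L$, and sections 7 and 8 conclude.

We work over $\mathbb C$. Moduli spaces are coarse, quotients are taken up to birational equivalence, and $\mathbb P(U)$ is the space of lines in $U$.

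\section{The Weyl group of $F_4$ and a square of involutions}

The group $W(B_4)$ consists of the signed permutation matrices, and $W(D_4)$ of those with an even number of minus signs. Let $r_0$ and $r$ be the reflections in the vectors $e_0$ and $\frac12(1,1,1,1)$. The group $W(F_4)$ is generated by $W(B_4)$ and $r$, and has order $1152$. It permutes $\Phi_1,\Phi_2,\Phi_3$, and the kernel of this action is $W(D_4)$. We set
\begin{equation}
w_1=1,\qquad w_2=r_0rr_0,\qquad w_3=r.
\end{equation}
Then $w_a^2=1$, $w_a\Phi_1=\Phi_a$, and $W(F_4)$ is the union of the three cosets $W(B_4)w_a$. In particular $W(D_4)$ acts on each $\Phi_a$ as the group of even signed permutations. Let $\bar\Phi_a$ be the set of four lines spanned by $\Phi_a$.

\begin{definition}
A \emph{desmic triple} in a vector space $L$ is an ordered triple of sets of four lines which some isomorphism $L\cong\mathbb C^4$ carries to $(\bar\Phi_1,\bar\Phi_2,\bar\Phi_3)$.
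\end{definition}

\begin{lemma}\label{DESMICGROUP}
\begin{enumerate}
\item The group of projectivities preserving each $\bar\Phi_a$ is $W(D_4)/\pm1$.
\item Let $w\in W(D_4)$, $w\neq\pm1$, act on each $\bar\Phi_a$ as the identity or as a transposition. Then it acts on all three as a transposition, and exactly one of $w,-w$ is a reflection.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A projectivity preserving $\bar\Phi_1$ is given by a monomial matrix. If it sends $(1,1,1,1)$ to a line of $\bar\Phi_2$, this matrix is a multiple of an element of $W(D_4)$.

(2) The sign of $w$ on each $\bar\Phi_a$ is $\det w$, and only $\pm1$ preserve all twelve lines. Hence $\det w=-1$, the three permutations are transpositions, and $w^2=\pm1$. Since $we_j=\pm e_j$ for some $j$, we have $w^2=1$. So the eigenvalue $-1$ has multiplicity one or three.
\end{proof}

For $b=1,2,3$ let $\sigma_b$ be the double transposition of $\{0,1,2,3\}$ exchanging $0$ and $b$, and let $X_b$ be its permutation matrix. Let $Z_b$ be the diagonal matrix with entry $1$ in the positions $0,b$ and $-1$ in the other two. We arrange nine symmetric involutions in a square:
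\begin{equation}\label{SQUARE}
(M_{ab})=\begin{pmatrix}Z_1&Z_2&Z_3\\X_1&X_2&X_3\\-Z_1X_1&-Z_2X_2&-Z_3X_3\end{pmatrix}.
\end{equation}
This is a form of the Mermin--Peres square, \cite{Me}. Let $N$ be the group of order $32$ generated by the $M_{ab}$. Let $\mathfrak T=\langle r_0,r\rangle$, a symmetric group on three letters. Finally let $\mathfrak S_3$ be the group of permutations of $e_1,e_2,e_3$.

\begin{lemma}\label{MERMIN}
\begin{enumerate}
\item Two entries of the square commute if they share a row or a column, and anticommute otherwise. Together with the identity, the entries form a basis of the symmetric $4\times4$ matrices.
\item Conjugation by $r_0$ exchanges the rows $2,3$, and conjugation by $r$ exchanges the rows $1,3$. Conjugation by $\mathfrak S_3$ permutes the columns. No signs occur.
\item $W(F_4)=N\rtimes(\mathfrak T\times\mathfrak S_3)$, $\ W(B_4)=N\rtimes(\langle r_0\rangle\times\mathfrak S_3)$, $\ W(D_4)=N\rtimes\mathfrak S_3$.
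\end{enumerate}
\end{lemma}

\begin{proof}
(1) The matrix $X_b$ commutes with $Z_b$ and anticommutes with the other two $Z_{b'}$, which gives the commutation rules. By these rules the ten matrices are eigenvectors for conjugation by $N$, with distinct characters. So they are independent.

(2) The claim on $\mathfrak S_3$ is clear. This group commutes with $r_0$ and $r$, so it suffices to consider the first column. In the basis $e_0+e_1$, $e_0-e_1$, $e_2+e_3$, $e_2-e_3$ its three entries are diagonal, with signs
\[
(+,+,-,-),\qquad(+,-,+,-),\qquad(-,+,+,-).
\]
On the four lines spanned by this basis, $r_0$ acts as the transposition $(12)$ and $r$ as $(13)$.

(3) By (2) the group $\mathfrak T\times\mathfrak S_3$ normalizes $N$ and permutes the nine positions faithfully, while $N$ only changes signs. The equalities follow by comparing orders.
\end{proof}

We define $\rho:W(F_4)\to\mathfrak S_3$ as the projection onto the last factor, and we let $w$ act on $V$ as $w\otimes\rho(w)$. This preserves the symplectic form up to sign. Notice that $\rho(w_a)=1$, and that on $W(B_4)$ the map $\rho$ is induced by the usual quotient $\mathfrak S_4\to\mathfrak S_3$.

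\section{The fibres of the Prym map}

Let $\mathcal P$ be the moduli space of pairs $(C,\eta)$ with $C$ of genus $3$ and $\eta\in\Pic^2C$. It is irreducible of dimension $9$.

Consider a simply branched cover $f:C\to\mathbb P^1$ of degree four, together with a square root $\eta$ of $f^*\mathcal O(1)$. Such data are determined up to finitely many choices by the twelve branch points, and they depend on $9$ moduli. Those with $\eta^{\otimes2}\cong\omega_C$ depend on $8$ moduli, and for the others $f$ is given by the complete pencil $|\eta^{\otimes2}|$. Thus a general point of $\mathcal P$ determines such a cover $f$, and $(C,\eta)$ is general exactly when the branch points of $f$ are general.

\begin{definition}
A \emph{$D_4$-cover with centre $t\in\mathbb P^1$} is a homomorphism to $W(D_4)$ from the fundamental group of the complement of $t$ and twelve other points. We require that the local monodromy be $-1$ at $t$ and a reflection at the other points, and that the image be transitive on $\bar\Phi_1$.
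\end{definition}

Such a homomorphism is surjective. Indeed its image is generated by reflections and maps onto $\mathfrak S_4$. After changing the signs of some $e_j$, it contains all permutation matrices. It also contains $-1$, hence the reflection in some $e_i+e_j$. So it is $W(D_4)$.

The actions on $\Phi_a$ and $\bar\Phi_a$ therefore define three towers of smooth connected curves
\begin{equation}
\begin{CD}
\tilde C_a @>{\pi_a}>> C_a @>{f_a}>> \mathbb P^1,\qquad a=1,2,3.
\end{CD}
\end{equation}
Here $f_a$ is simply branched at the twelve points and $\pi_a$ is branched on $B_a=f_a^*(t)$. We obtain three points $(C_a,\eta_a,B_a)$ of $\mathcal R$.

Conversely, let $(C,\eta,B)\in\mathcal R$ be general, with $B=f^*(t)$. Identify a general fibre of $f\circ\pi$ with $\Phi_1$, in such a way that $\iota=-1$. The monodromy of $f\circ\pi$ is then a $D_4$-cover, unique up to conjugation in $W(B_4)$. So the three points are determined by any one of them. This is the tetragonal construction. The second part of the next statement is due to Nagaraj and Ramanan, \cite{NR} 9.9 and 9.12; we include the argument.

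\begin{proposition}\label{TRIPLE}
Consider a $D_4$-cover with general branch points.
\begin{enumerate}
\item The pairs $(C_a,\eta_a)$ are three distinct general points of $\mathcal P$. They do not change when the centre is moved.
\item The three points $(C_a,\eta_a,B_a)$ form a fibre of $\mathfrak p$, if the centre is general.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The pairs are general because the branch points are. An isomorphism between two of them induces an automorphism of $\mathbb P^1$ preserving twelve general points, hence the identity. Then the actions of $W(D_4)$ on two of the sets $\bar\Phi_a$ would have the same kernel. This is false: row $a$ of the square acts trivially on $\bar\Phi_a$ and nontrivially on the other two sets.

To move the centre from $t$ to $t'$, we multiply the monodromy by the character with values $\pm1$ ramified at $t$ and $t'$. Suppose that $\tilde C_a$ is defined by $\sqrt g$, where ${\rm div}(g)=B_a-2D$, so that $\eta_a\cong\mathcal O(D)$. The new double cover is defined by $\sqrt{g\cdot f_a^*h}$, where ${\rm div}(h)=t'-t$. Hence $\eta_a$ is unchanged.

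(2) Let $a\neq b$. For $v\in\Phi_a$ and $v'\in\Phi_b$ we have $v\cdot v'=\pm\frac12$. The relation $v\cdot v'=\frac12$ defines a correspondence, hence a homomorphism $\gamma:J\tilde C_a\to J\tilde C_b$ with transpose $\gamma^t$. On a fibre over $\mathbb P^1$ one counts
\[
\gamma(v+\iota v)=(1+\iota)\gamma(v)=\sum_{v'\in\Phi_b}v',\qquad
\gamma^t\gamma(v)=2(v-\iota v)+2\sum_{v''\in\Phi_a}v''.
\]
All fibres over $\mathbb P^1$ are linearly equivalent. So $\gamma$ vanishes on $\pi_a^*JC_a$, its image lies in the Prym variety $P_b$, and $\gamma^t\gamma=2(1-\iota)$.

The group $\Ker(1-\iota)$ is generated by $\pi_a^*JC_a$ and the differences of the ramification points of $\pi_a$, cf. \cite{Mu}. The correspondence sends each of these points to the sum of the four ramification points of $\pi_b$. Hence $\gamma$ vanishes on $\Ker(1-\iota)$, and we can write
\[
\gamma=\phi\circ(1-\iota),\qquad\gamma^t=\psi\circ(1-\iota),
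\]
with $\phi:P_a\to P_b$ and $\psi:P_b\to P_a$. On $P_a$ we have $\gamma=2\phi$ and $\gamma^t\gamma=4$. Therefore $\psi\phi=1$, and $\phi$ is an isomorphism preserving the polarizations. By (1) and Theorem \ref{DEGREE} the three points fill a fibre of $\mathfrak p$.
\end{proof}

We call $\{(C_a,\eta_a)\}$ a \emph{triple} of $\mathcal P$. The triples partition a dense open set of $\mathcal P$. Let $\mathcal H\subset\Sym^3\mathcal P$ be the closure of the family of triples, so that $\mathcal P\dashrightarrow\mathcal H$ has degree three. We fix the notation
\begin{equation}
k:=\mathbb C(\mathcal H)\subset k':=\mathbb C(\mathcal P).
\end{equation}

\begin{lemma}\label{CARTESIAN}
Let $\mathcal X\dashrightarrow\mathcal Y$ and $\mathcal X\dashrightarrow\mathcal P$ be dominant maps of irreducible varieties. Assume that a general fibre of the first map is sent bijectively onto a triple by the second. Then $k\subset\mathbb C(\mathcal Y)$ and $\mathbb C(\mathcal X)=\mathbb C(\mathcal Y)\otimes_kk'$.
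\end{lemma}

\begin{proof}
The map $\mathcal X\dashrightarrow\mathcal H$ is constant on the general fibres over $\mathcal Y$, so it factors through $\mathcal Y$. The induced map to $\mathcal Y\times_{\mathcal H}\mathcal P$ is bijective over a general point of $\mathcal Y$.
\end{proof}

By Proposition \ref{TRIPLE} the lemma applies to $\mathfrak p$, and gives
\begin{equation}\label{FIRST}
\mathbb C(\mathcal R)=\mathbb C(\mathcal A)\otimes_kk'.
\end{equation}

\section{The plane quartic associated to a Lagrangian subspace}

Let $S$ be the blowing up of four general points $p_0,\dots,p_3\in\mathbb P^2$, with exceptional curves $E_j$, and let $H$ be the class of a line. The group $\mathfrak S_4$ acts on this quintic Del Pezzo surface by the projectivities permuting the points.

Let $\epsilon_1,\epsilon_2,\epsilon_3\in\mathbb P(U)$ be three points permuted by $\mathfrak S_3$ according to their indices. The pencil of lines through $p_j$ defines a morphism
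\[
\xi_j:S\to\mathbb P(U).
\]
We normalize it by sending the line $\overline{p_jp_{\sigma_b(j)}}$ to $\epsilon_b$, for $b=1,2,3$. Checking on these three lines we find
\begin{equation}\label{EQUIV}
\xi_{\sigma(j)}\circ\sigma=\rho(\sigma)\circ\xi_j,\qquad\sigma\in\mathfrak S_4.
\end{equation}
To a point $s\in S$ we attach the Lagrangian subspace
\begin{equation}
\Lambda_s:=\bigoplus_{j}\,e_j\otimes\xi_j(s)\subset V.
\end{equation}
These are the fibres of a subbundle $\Lambda\cong\bigoplus_j\mathcal O_S(E_j-H)$ of $V\otimes\mathcal O_S$. If $w\in W(B_4)$ has image $\sigma\in\mathfrak S_4$, then $w\Lambda_s=\Lambda_{\sigma(s)}$ by (\ref{EQUIV}).

For $L\in\mathbb L$ the symplectic form gives a map $\Lambda\to L^*\otimes\mathcal O_S$. Its degeneracy divisor is
\begin{equation}
C_L:=\{s\in S\mid L\cap\Lambda_s\neq0\}\in|4H-\textstyle\sum E_j|.
\end{equation}
We denote its cokernel by $\mathcal K_L$, and we set $\eta_L:=\mathcal K_L(-H)$.

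\begin{proposition}\label{QUARTIC}
Let $L$ be general and $C=C_L$. Then:
\begin{enumerate}
\item $C$ maps isomorphically onto a smooth plane quartic through $p_0,\dots,p_3$;
\item $\mathcal K_L$ is a line bundle on $C$, and $\mathcal K_L^{-1}$ has fibres $L\cap\Lambda_s$;
\item $\eta_L^{\otimes2}\cong\mathcal O_C(2H-\sum E_j)\cong\omega_C^{\otimes2}(-\sum p_j)$;
\item $H^0(\mathcal K_L)=L^*$ and $h^0(\eta_L(p_j))=1$ for every $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Locally on $\mathbb L$, the Lagrangians meeting $L$ in dimension at least $m$ correspond to the symmetric matrices of corank at least $m$. For $m=1$ they form a hypersurface. This is smooth outside the locus $m=2$, which has codimension three.

Since $\Sp(V)$ is transitive on $\mathbb L$, Kleiman's theorem \cite{Kl} applies to the morphism $s\mapsto\Lambda_s$. For a general $L$ it shows that $C$ is smooth, that $C$ contains no $E_j$, and that $\dim L\cap\Lambda_s=1$ along $C$. As $C\cdot E_j=1$, we obtain (1).

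The cokernel of $\Lambda_s\to L^*$ is $(L\cap\Lambda_s)^*$. This gives (2) and the exact sequence
\[
0\to\mathcal K_L^{-1}\to\Lambda|_C\to L^*\otimes\mathcal O_C\to\mathcal K_L\to0.
\]
Taking determinants we find $\mathcal K_L^{\otimes2}\cong\mathcal O_C(4H-\sum E_j)$, which is (3).

For (4) we use the resolution $0\to\Lambda\to L^*\otimes\mathcal O_S\to\mathcal K_L\to0$. The sheaves $\mathcal O_S(E_j-H)$, $\mathcal O_S(E_j-2H)$ and $\mathcal O_S(-H)$ have no cohomology. Hence $H^0(\mathcal K_L)=L^*$ and $h^0(\eta_L)=h^1(\eta_L)=0$. Riemann--Roch gives $h^0(\eta_L(p_j))=1$.
\end{proof}

Let $\mathcal R'$ be the moduli space of triples $(C,\eta,B')$, where $(C,\eta)\in\mathcal P$ and $B'\in|\omega_C^{\otimes2}\otimes\eta^{-2}|$ is reduced. Replacing $\eta$ by $\omega_C\otimes\eta^{-1}$ identifies it with $\mathcal R$, so it is irreducible of dimension $10$. However we keep the two spaces distinct, since their maps to $\mathcal P$ are different. We have constructed a $W(B_4)$-invariant rational map
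\begin{equation}
\Psi:\mathbb L\dashrightarrow\mathcal R',\qquad\Psi(L)=(C_L,\eta_L,p_0+\dots+p_3).
\end{equation}

\begin{theorem}\label{PSI}
$\Psi$ induces a birational map $\mathbb L/W(B_4)\dashrightarrow\mathcal R'$.
\end{theorem}

\begin{proof}
The dimensions agree, so it suffices to prove generic injectivity. Let $L,L'$ be as in Proposition \ref{QUARTIC}, with $L$ general and $\Psi(L)=\Psi(L')$. An isomorphism of the two triples is induced by a projectivity permuting the points $p_j$. After acting with $W(B_4)$, we may therefore assume $C_L=C_{L'}=C$ and $\mathcal K_L\cong\mathcal K_{L'}=:\mathcal K$.

Since $H^0(\mathcal K)=L^*$, the space $L$ is spanned by the fibres of the inclusion
\[
\mathcal K^{-1}\to\Lambda|_C=\bigoplus_j\mathcal O_C(E_j-H).
\]
The $j$-th component of this inclusion is a section of $\eta_L(p_j)$. It is nonzero, because $L$ cannot lie in a symplectic subspace of dimension six. By Proposition \ref{QUARTIC}(4) it is unique up to a scalar. The same holds for $L'$. Hence $L'=\tau L$, where $\tau$ acts on $e_j\otimes U$ as a nonzero scalar $\tau_j$.

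Choose a basis $u_1,u_2$ of $U$ and write
\begin{equation}\label{CHART}
L=\{v\otimes u_1+Av\otimes u_2\mid v\in\mathbb C^4\},
\end{equation}
where $A=(a_{ij})$ is a general symmetric matrix. Then $\tau L$ is Lagrangian exactly when $(\tau_i^2-\tau_j^2)a_{ij}=0$ for all $i,j$. So $\tau$ is a scalar times a diagonal matrix of signs, and $L'\in W(B_4)\cdot L$.
\end{proof}

\section{Desmic tetrahedra in a Lagrangian subspace}

We now compare the three curves
\begin{equation}
C_{w_aL}=\{s\in S\mid L\cap w_a\Lambda_s\neq0\},\qquad a=1,2,3.
\end{equation}
They are mapped to the same line $T$ by the pencil of conics $|2H-\sum E_j|$. We first work on a single conic.

\begin{proposition}\label{KEY}
Let $Q$ be a smooth member of the pencil and let $L$ be general. For each $a$ there are exactly four points $s\in Q$ with $L\cap w_a\Lambda_s\neq0$. These intersections are lines, and the three sets of four lines are a desmic triple in $L$.
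\end{proposition}

\begin{proof}
We identify $Q$ with $\mathbb P(U)$ by $\xi_0$. The double transpositions $\sigma_b$ preserve the three singular conics of the pencil, hence they preserve $Q$. So they induce a Klein four group of automorphisms of $\mathbb P(U)$. Lift its involutions to $\tau_1,\tau_2,\tau_3\in\SL(U)$, and set $\tau_0=1$. The three lifts anticommute and form a basis of $\mathfrak{sl}(U)$.

By (\ref{EQUIV}) we have $\xi_b=\xi_0\circ\sigma_b$. Therefore, for $x\in Q=\mathbb P(U)$,
\[
\Lambda_x=\bigoplus_je_j\otimes\tau_jx=g(\mathbb C^4\otimes x),\qquad g:=\bigoplus_j\tau_j\in\Sp(V).
\]
Consider the following three copies of $\SL(U)$ in $\Sp(V)$:
\[
G_a:=w_a\,g\,(1\otimes\SL(U))\,g^{-1}w_a.
\]
Since $g(1\otimes\tau_b)g^{-1}=Z_b\otimes\tau_b$, Lemma \ref{MERMIN}(2) shows that the Lie algebra of $G_a$ is spanned by
\[
M_{a1}\otimes\tau_1,\qquad M_{a2}\otimes\tau_2,\qquad M_{a3}\otimes\tau_3.
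\]
Let $a\neq a'$. Then $M_{ab}\otimes\tau_b$ and $M_{a'b'}\otimes\tau_{b'}$ commute: both factors commute if $b=b'$, and both anticommute if $b\neq b'$. Hence \emph{the groups $G_1,G_2,G_3$ commute with each other.}

The group $G_a$ permutes the subspaces $w_a\Lambda_x$ through its standard action on $x$. Each of these subspaces is the fixed space of a unipotent subgroup of $G_a$, so it is preserved by the other two groups. Thus $h=h_1h_2h_3$, with $h_a\in G_a\cong\SL(U)$, satisfies
\begin{equation}\label{MOVE}
h\,(w_a\Lambda_x)=w_a\Lambda_{h_ax}.
\end{equation}
It follows that, if the statement holds for $L$, it holds for $hL$.

Now take $L_y=\mathbb C^4\otimes y$, with $y\in\mathbb P(U)$ general. This subspace is preserved by each $w_a$. It meets $w_a\Lambda_x$ exactly when $x$ belongs to the set $O_y=\{\tau_j^{-1}y\}$ of four points. The four intersections are the lines $w_ae_j\otimes y$, that is $\bar\Phi_a\otimes y$. So the statement holds for $L_y$, and hence for all $hL_y$.

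It remains to see that these subspaces are dense in $\mathbb L$. By (\ref{MOVE}) the subspace $hL_y$ determines the three sets $h_aO_y$. In a suitable coordinate $O_y=\{\pm y,\pm1/y\}$, whose cross ratio is a nonconstant function of $y$. So $hL_y$ determines $y$, and then each $h_a$, up to finitely many choices. Thus the map
\[
\SL(U)^3\times\mathbb P(U)\to\mathbb L,\qquad(h,y)\mapsto hL_y,
\]
is generically finite. Both varieties have dimension $10$, so it is dominant.
\end{proof}

\begin{theorem}\label{TRIALITY}
Let $L$ be general and put $(C_a,\eta_a)=(C_{w_aL},\eta_{w_aL})$. These three pairs form a triple of $\mathcal P$. More precisely, they are obtained from a $D_4$-cover of $T$ whose maps $f_a:C_a\to T$ are those given by the pencil of conics.
\end{theorem}

\begin{proof}
By Theorem \ref{PSI} each pair $(C_a,\eta_a)$ is general in $\mathcal P$. By Proposition \ref{QUARTIC}(3) the map $f_a$ is defined by $|\eta_a^{\otimes2}|$, so it is simply branched at twelve general points.

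The property in Proposition \ref{KEY} is constructible in the pair $(Q,L)$. Hence, for a general $L$, it holds for all $Q$ in a dense open set $T^\circ\subset T$. By Lemma \ref{DESMICGROUP}(1) this family of desmic triples has a monodromy
\[
m:\pi_1(T^\circ)\to W(D_4)/\pm1,
\]
and the action of $m$ on $\bar\Phi_a$ is the monodromy of $f_a$. By Lemma \ref{DESMICGROUP}(2) the three maps $f_a$ have the same twelve branch points. Moreover the local monodromy of $m$ is trivial at all other points, and at a branch point it lifts to a unique reflection.

Choose standard loops around the twelve points, with product $1$. The product of the corresponding reflections is $1$ or $-1$. In the first case $m$ lifts to $W(D_4)$ and defines an \'etale double cover of each $C_a$. In the second case it lifts to a $D_4$-cover with arbitrary centre. In both cases let $\eta_a^\flat$ be the line bundle defining the resulting double cover of $C_a$. Put
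\[
\theta_a:=\eta_a^\flat\ \text{ in the first case},\qquad\theta_a:=\eta_a^\flat\otimes\eta_a^{-1}\ \text{ in the second}.
\]
Then $\theta_a$ is a $2$-torsion point of $JC_a$. It depends only on $L$, since the lift of $m$ is fixed by its local monodromies and $\eta_a^\flat$ does not depend on the centre. As $L$ varies in a dense open set of $\mathbb L$, it is a continuous section of a finite \'etale cover, hence an algebraic one.

We claim that $\theta_a=0$. Otherwise the map $L\mapsto\Psi(w_aL)$ would lift to the cover of $\mathcal R'$ which parametrizes nonzero $2$-torsion points of $JC$. This cover has degree $63$. It is irreducible, because $\mathcal R_3$ is irreducible and $\mathcal R'\to\mathcal M_3$ has irreducible general fibre. But the degree of $\Psi$ divides $|W(B_4)/\pm1|=192$, which is not a multiple of $63$. This proves the claim.

In the first case the double cover of $C_1$ is therefore split. So the monodromy preserves a subset of $\Phi_1$ containing one vector from each pair $\pm e_j$. It fixes half the sum of these vectors, which is an element of $\Phi_2\cup\Phi_3$. This contradicts the irreducibility of $C_2$ and $C_3$. Hence we are in the second case, and $\eta_a^\flat\cong\eta_a$ for all $a$.
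\end{proof}

Let us set $\mathcal B:=\mathbb L/W(F_4)$. By Theorem \ref{PSI} we have a map $\mathcal R'\dashrightarrow\mathcal B$, whose general fibre consists of the points $\Psi(w_aL)$. By Theorem \ref{TRIALITY} and Lemma \ref{CARTESIAN} we obtain $k\subset\mathbb C(\mathcal B)$ and
\begin{equation}\label{SECOND}
\mathbb C(\mathcal R')=\mathbb C(\mathcal B)\otimes_kk'.
\end{equation}

\section{Rational quotients of the Lagrangian Grassmannian}

We first linearize the action on $\mathbb L$, and then compute the invariants of $N$.

\begin{proposition}\label{LINEAR}
$\mathbb L$ is $W(F_4)$-equivariantly birational to the space of symmetric $4\times4$ matrices, with the action by conjugation.
\end{proposition}

\begin{proof}
Let $\mathcal F=O_4/W(B_4)$ be the variety of unordered decompositions of $\mathbb C^4$ into four orthogonal lines. Diagonalizing the matrix $A$ in (\ref{CHART}), we can write a general $L$ as
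\[
L=\bigoplus_j\ell_j\otimes x_j,
\]
where $\{\ell_j\}\in\mathcal F$ and the points $x_j\in\mathbb P(U)$ are distinct. This expression is intrinsic, since the $x_j$ are the points $x$ such that $L$ meets $\mathbb C^4\otimes x$. So we have a dominant map $\varphi:\mathbb L\dashrightarrow\mathcal F$, which is $O_4$-equivariant and $\GL(U)$-invariant.

The kernel of the action of $O_4$ on $\mathcal F$ is a finite normal subgroup, hence it is $\pm1$. Thus $W(F_4)/\pm1$ acts faithfully on $\mathcal F$. By Hilbert's Theorem 90 there is a rational map $h:\mathcal F\dashrightarrow\GL(U)$ such that $h(wy)=\rho(w)h(y)$. Define
\[
\beta(L):=\bigl(1\otimes h(\varphi(L))^{-1}\bigr)L.
\]
Since $\varphi\circ\beta=\varphi$, this is a birational map of $\mathbb L$. It satisfies
\[
\beta\bigl((w\otimes\rho(w))L\bigr)=(w\otimes1)\beta(L).
\]
Finally $w\otimes1$ preserves the chart (\ref{CHART}) and acts on it by $A\mapsto wAw^{-1}$.
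\end{proof}

\begin{theorem}\label{RATIONAL}
Let $\Gamma\subset\mathfrak T$ and $\Gamma'\subset\mathfrak S_3$ be subgroups. Then the quotient of $\mathbb L$ by $N\rtimes(\Gamma\times\Gamma')$ is rational.
\end{theorem}

\begin{proof}
We use Proposition \ref{LINEAR} and write a symmetric matrix as $n_0I+\sum n_{ab}M_{ab}$. By Lemma \ref{MERMIN} the coordinate $n_0$ is invariant, and $\mathfrak T\times\mathfrak S_3$ permutes the rows and the columns of $(n_{ab})$. Conjugation by $M_{ab}$ changes the signs of the four entries outside row $a$ and column $b$. These changes generate the group of all sign changes which preserve the products
\[
u_a:=n_{a1}n_{a2}n_{a3},\qquad v_b:=n_{1b}n_{2b}n_{3b}.
\]
By Galois theory, the field of $N$-invariants is generated by $n_0$ and the $n_{ab}^2$, $u_a$, $v_b$. Let $\Pi:=u_1u_2u_3=v_1v_2v_3$, and consider the ten invariants
\begin{equation}
z_0:=\frac{n_0^2}{\Pi},\qquad z_{ab}:=\frac{n_0\,n_{ab}^2}{u_av_b}.
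\end{equation}
They satisfy
\[
\prod_{a,b}z_{ab}=\frac{n_0^9}{\Pi^4}=n_0z_0^4,\qquad\prod_bz_{ab}=\frac{n_0^3}{u_a\Pi},\qquad\prod_az_{ab}=\frac{n_0^3}{v_b\Pi}.
\]
From these formulae we recover in turn $n_0$, $\Pi$, $u_a$, $v_b$ and $n_{ab}^2$. So the ten functions generate the field of $N$-invariants. The group $\mathfrak T\times\mathfrak S_3$ fixes $z_0$ and permutes the rows and columns of $(z_{ab})$. Hence $\mathbb L/N$ is equivariantly birational to the linear representation $\mathbb C\oplus(\mathbb C^3\otimes\mathbb C^3)$.

This representation has a faithful summand $U\oplus U$, where $\mathfrak T$ acts on the first copy and $\mathfrak S_3$ on the second. We apply the no-name lemma, \cite{BK}, as is done in \cite{SB, V}. It says that $(V'\oplus V'')/G$ is birational to $V'/G\times V''$ if the finite group $G$ acts faithfully on $V'$. Our quotient is therefore birational to
\[
U/\Gamma\times U/\Gamma'\times\mathbb C^6.
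\]
The first two factors are unirational surfaces, hence rational.
\end{proof}

\section{Moduli of abelian fourfolds of type $(1,2,2,2)$}

The spaces $\mathcal A$ and $\mathcal B$ are both fibred over $\mathcal H$. They arise from two different pencils on a general $(C,\eta)$, namely $|\eta^{\otimes2}|$ and $|\omega_C^{\otimes2}\otimes\eta^{-2}|$. We show that the two fibrations are birationally the same.

\begin{proposition}\label{CONICS}
The fields $\mathbb C(\mathcal A)$ and $\mathbb C(\mathcal B)$ are isomorphic over $k$.
\end{proposition}

\begin{proof}
A general curve of genus $3$ has no automorphisms. So the generic point of $\mathcal P$ gives a curve $C$ over $k'$ and a $k'$-point $\eta$ of its Picard scheme. Recall the homomorphism
\[
\partial:\Pic_{C/k'}(k')\to\Br(k'),
\]
which vanishes on the line bundles defined over $k'$. With a suitable choice of sign, a nonempty linear system $|M|$ is a Severi--Brauer variety of class $\partial(M)$.

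The generic fibres of $\mathcal R$ and $\mathcal R'$ over $\mathcal P$ are birational to the conics $|\eta^{\otimes2}|$ and $|\omega_C^{\otimes2}\otimes\eta^{-2}|$. Since $\partial(\omega_C)=0$, their classes are opposite. The class of a conic is killed by $2$, so the two classes are equal.

By (\ref{FIRST}) and (\ref{SECOND}), the fields $\mathbb C(\mathcal A)$ and $\mathbb C(\mathcal B)$ become over $k'$ the function fields of these conics. Hence they are themselves function fields of conics over $k$, whose classes have the same image in $\Br(k')$. As $[k':k]=3$, restriction to $k'$ is injective on the $2$-torsion of $\Br(k)$. So the two conics over $k$ have the same class, and they are isomorphic.
\end{proof}

\begin{theorem}[Theorem A]
$\mathcal A_4^{(1,2,2,2)}$ and $\mathcal A_4^{(1,1,1,2)}$ are rational.
\end{theorem}

\begin{proof}
By Proposition \ref{CONICS} the first space is birational to $\mathbb L/W(F_4)$, which is rational by Theorem \ref{RATIONAL}. The second case follows from Theorem \ref{DUAL}.
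\end{proof}

\begin{theorem}[Theorem B]
The Prym map $\mathfrak p$ is birationally equivalent to the map $\mathbb L/W(B_4)\to\mathbb L/W(F_4)$. Its monodromy group is $\mathfrak S_3$, and both $\mathcal R$ and the Galois closure of $\mathfrak p$ are rational.
\end{theorem}

\begin{proof}
Tensor the isomorphism of Proposition \ref{CONICS} with $k'$. By (\ref{FIRST}), (\ref{SECOND}) and Theorem \ref{PSI} we obtain diagram (\ref{MAIN}). The group $W(F_4)/\pm1$ acts faithfully on $\mathbb L$. So the Galois closure is $\mathbb L/W(D_4)$, with group $\mathfrak T\cong\mathfrak S_3$. The rationality statements follow from Lemma \ref{MERMIN}(3) and Theorem \ref{RATIONAL}.
\end{proof}

\section{Principally polarized fourfolds with a point of order two}

Let $Y$ be an abelian fourfold with a polarization of type $(1,1,1,2)$, and let $K\cong(\mathbb Z/2)^2$ be the kernel of the polarization. For a nonzero $\kappa\in K$, the quotient $A=Y/\kappa$ is principally polarized. The \'etale double cover $Y\to A$ corresponds to a point $\mu$ of order two in $\hat A=A$. Conversely $(A,\mu)$ determines $(Y,\kappa)$. Using Theorem \ref{DUAL} we thus obtain a map of degree three
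\[
\mathcal{RA}_4\to\mathcal A.
\]

Now let $P$ be the Prym variety of a general $(C,\eta,B)$. Its dual is $Y=J\tilde C/\pi^*JC$, with polarization $1-\iota:Y\to P$. Hence $K$ is generated by the differences of the ramification points $q_1,\dots,q_4$ of $\pi$. Both $2q_i$ and $\sum q_i$ are linearly equivalent to divisors pulled back from $C$. So the three nonzero elements of $K$ correspond to the three partitions of $B$ into two pairs.

Let $\mathcal R^\sharp\to\mathcal R$ be the cover of degree three given by the choice of such a partition. We have shown that, birationally,
\begin{equation}\label{PRODUCT}
\mathcal R^\sharp=\mathcal R\times_{\mathcal A}\mathcal{RA}_4.
\end{equation}
Let $\Gamma'\subset\mathfrak S_3$ be generated by the transposition of $e_2$ and $e_3$, and consider the groups
\[
W':=N\rtimes(\langle r_0\rangle\times\Gamma')\ \subset\ W'':=N\rtimes(\mathfrak T\times\Gamma').
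\]

\begin{proposition}\label{LEVEL}
$\mathcal{RA}_4$ is birational to $\mathbb L/W''$.
\end{proposition}

\begin{proof}
The group $W'$ is the stabilizer in $W(B_4)$ of the partition $\{0,1\},\{2,3\}$. By Theorem \ref{PSI}, the quotient $\mathbb L/W'$ is birational to the space of triples $(C,\eta,B')\in\mathcal R'$ with a partition $B'=B_1'+B_2'$ into two pairs. Let $B_i\in|\omega_C(-B_i')|$ be the pair residual to $B_i'$ on the line joining its points. Then $B_1+B_2\in|\eta^{\otimes2}|$, and the operation is reversible. So we obtain a map
\[
\Theta:\mathbb L\dashrightarrow\mathcal R^\sharp
\]
which induces a birational map from $\mathbb L/W'$. The divisor $B_1+B_2$ of $\Theta(L)$ is the fibre of $C_L\to T$ over the point $t_1$ given by the conic $\overline{p_0p_1}\cup\overline{p_2p_3}$.

Apply Theorem \ref{TRIALITY} with centre $t_1$, and then Proposition \ref{TRIPLE}. We find that the three points $\Theta(w_aL)$ map bijectively onto a fibre of $\mathfrak p$. Since $W''$ is the union of the cosets $W'w_a$, the map $\mathcal R^\sharp\dashrightarrow\mathcal A$ factors as
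\begin{equation}\label{FACTOR}
\mathcal R^\sharp\dashrightarrow\mathbb L/W''\dashrightarrow\mathcal A.
\end{equation}
By (\ref{PRODUCT}) a general fibre of the composition is a product $I\times J$. Here $I$ is the fibre of $\mathfrak p$ and $J=K\setminus\{0\}$. The fibres of the first map in (\ref{FACTOR}) divide $I\times J$ into three blocks, permuted by the monodromy. We have just seen that each block is the graph of a function $I\to J$.

Let the centre of a general $D_4$-cover move along $\mathbb P^1$. By Proposition \ref{TRIPLE} the three points of $I$ vary rationally with the centre. On the other hand $f_1$ has monodromy $\mathfrak S_4$, which induces all permutations of the three partitions of $B_1$. So the monodromy group of $I\times J$ contains every permutation of $J$, acting trivially on $I$.

Take a point $(i,\kappa)$ of a block. The transposition of $J$ which fixes $\kappa$ fixes this point, so it preserves the block. As the block is a graph, the transposition fixes every value of the corresponding function. Hence the block is $I\times\{\kappa\}$. Therefore the maps from $\mathcal R^\sharp$ to $\mathbb L/W''$ and to $\mathcal{RA}_4$ have the same general fibres, and the statement follows.
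\end{proof}

\begin{theorem}[Theorem C]
$\mathcal{RA}_4$ is rational, and there is a dominant rational map $\mathbb P^{10}\dashrightarrow\mathcal A_4$ of degree $255$.
\end{theorem}

\begin{proof}
The first statement follows from Proposition \ref{LEVEL} and Theorem \ref{RATIONAL}. The forgetful map $\mathcal{RA}_4\to\mathcal A_4$ has degree $2^8-1$, which gives the second.
\end{proof}

\begin{remark}
By restriction and corestriction, the unramified cohomology groups of $\mathbb C(\mathcal A_4)$ in positive degree, with finite coefficients, are killed by $255$. In particular no $2$-torsion class of Artin--Mumford type can obstruct the rationality of $\mathcal A_4$.
\end{remark}

\begin{thebibliography}{EPW}

\bibitem[BCV]{BCV} F. Bardelli, C. Ciliberto, A. Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. 96 (1995), 115--147.

\bibitem[Be]{Be} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. 48 (2000), 39--64.

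\bibitem[BL]{BL} Ch. Birkenhake, H. Lange, \emph{An isomorphism between moduli spaces of abelian varieties}, Math. Nachr. 253 (2003), 3--7.

\bibitem[BK]{BK} F. Bogomolov, P. Katsylo, \emph{Rationality of some quotient varieties}, Mat. Sb. 126 (1985), 584--589.

\bibitem[Ca]{Ca} F. Catanese, \emph{On the rationality of certain moduli spaces related to curves of genus 4}, Lecture Notes in Math. 1008 (1983), 30--50.

\bibitem[Cl]{Cl} H. Clemens, \emph{Double solids}, Adv. Math. 47 (1983), 107--230.

\bibitem[DSS]{DSS} M. Dittmann, R. Salvati Manni, N. Scheithauer, \emph{Harmonic theta series and the Kodaira dimension of $\mathcal A_6$}, Algebra Number Theory 15 (2021), 271--285.

\bibitem[Do1]{Do1} R. Donagi, \emph{The unirationality of $\mathcal A_5$}, Ann. of Math. 119 (1984), 269--307.

\bibitem[Do2]{Do2} R. Donagi, \emph{The fibers of the Prym map}, Contemp. Math. 136 (1992), 55--125.

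\bibitem[EPW]{EPW} D. Eisenbud, S. Popescu, C. Walter, \emph{Lagrangian subbundles and codimension 3 subcanonical subschemes}, Duke Math. J. 107 (2001), 427--467.

\bibitem[FV]{FV} G. Farkas, A. Verra, \emph{The universal abelian variety over $\mathcal A_5$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 521--542.

\bibitem[Hu]{Hu} R. W. H. T. Hudson, \emph{Kummer's quartic surface}, Cambridge University Press, 1905.

\bibitem[HS]{HS} K. Hulek, G. K. Sankaran, \emph{The geometry of Siegel modular varieties}, Adv. Stud. Pure Math. 35 (2002), 89--156.

\bibitem[Kan]{Kan} V. Kanev, \emph{Hurwitz spaces of quadruple coverings of elliptic curves and the moduli space of abelian threefolds $\mathcal A_3(1,1,4)$}, arXiv:math/0308006.

\bibitem[Kat]{Kat} P. Katsylo, \emph{Rationality of the moduli variety of curves of genus 3}, Comment. Math. Helv. 71 (1996), 507--524.

\bibitem[Kl]{Kl} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.

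\bibitem[KLV]{KLV} A. L. Knutsen, M. Lelli-Chiesa, A. Verra, \emph{(Uni)rational parametrizations of $\mathcal R_{g,2}$, $\mathcal R_{g,4}$ and $\mathcal R_{g,6}$ in low genera}, arXiv:2310.16635.

\bibitem[LS]{LS} D. Loughran, G. K. Sankaran, \emph{Rationality and arithmetic of the moduli of abelian varieties}, Moduli 2 (2025), e2.

\bibitem[Me]{Me} N. D. Mermin, \emph{Simple unified form for the major no-hidden-variables theorems}, Phys. Rev. Lett. 65 (1990), 3373--3376.

\bibitem[Mu]{Mu} D. Mumford, \emph{Prym varieties I}, in Contributions to Analysis, Academic Press, 1974, 325--350.

\bibitem[NR]{NR} D. S. Nagaraj, S. Ramanan, \emph{Polarisations of type $(1,2,\dots,2)$ on abelian varieties}, Duke Math. J. 80 (1995), 157--194.

\bibitem[NO]{NO} J. C. Naranjo, A. Ortega, \emph{Global Prym-Torelli for double coverings ramified in at least 6 points}, arXiv:2005.11108.

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Invariant theory for $S_5$ and the rationality of $M_6$}, Compositio Math. 70 (1989), 13--25.

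\bibitem[V]{V} A. Verra, \emph{The Igusa quartic and the Prym map, with some rational moduli}, arXiv:2003.09992.

\bibitem[Wa]{Wa} H. Wang, \emph{The Kodaira dimension and minimal models of $\mathcal A_6$}, arXiv:2610.40136.

\end{thebibliography}

\end{document}
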